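# Packing by prediction and a single-tower regularity lemma for bounded VC₂ dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kupavskii and Zhivotovskiy derived Haussler's packing lemma from the error bound of a deterministic learning algorithm. We apply their idea to random grids and obtain a packing theorem for $k$-graphs of bounded VC$_{k-1}$ dimension, with the optimal exponent. It implies that 3-graphs of bounded VC₂ dimension have regular partitions of single-tower size. This proves a conjecture of Gishboliner, Shapira and Wigderson, whose bound was a double tower. We also save one Ackermann level in every uniformity, and show that homogeneous partitions of the pairs require $2^{\varepsilon^{-\Theta(1)}}$ parts in the worst case.

## 1. Introduction

### Definitions

All sets are finite, measures are uniform, and $\varepsilon,\eta\in(0,1/2]$. Two functions are *$\varepsilon$-close* if they differ with probability at most $\varepsilon$. We write $x_{-i}$ for the tuple $x$ with coordinate $i$ deleted. The letter $C$ denotes constants depending only on $k$ and $d$.

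Let $A_1(x)=2^x$ and $A_{j+1}(x)=A_j^{(x)}(1)$, where the superscript denotes iteration and arguments are rounded up. Put $\operatorname{twr}=A_2$, and let $\log^*M$ be the least $h$ with $\operatorname{twr}(h)\ge M$.

A function $H:V_1\times\dots\times V_k\to\{0,1\}$ has *dimension at most $d$* if, for every $i$, no box $\prod_{j\ne i}B_j$ with all $|B_j|=d+1$ is shattered by the slices obtained by fixing coordinate $i$. We identify a $k$-graph on $V$ with its indicator function on $V^k$. Its dimension is then the usual VC$_{k-1}$ dimension.

A bipartite graph on $X\times Y$ of density $p$ is *$\theta$-quasirandom* if $\big|e(X',Y')-p|X'||Y'|\big|\le\theta|X||Y|$ for all $X'\subseteq X$ and $Y'\subseteq Y$.

A *$(t,\ell)$-decomposition* of a 3-graph $H$ partitions the vertices into at most $t$ classes, and the pairs between each two classes into at most $\ell$ bipartite graphs. A *triad* consists of three distinct classes $X,Y,Z$ and one of these graphs between each two of them. Let $\delta$ be the product of the three densities, $T$ the set of triangles, and $\alpha$ the density of $H$ on $T$. Put $F=(H-\alpha)1_T$.

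The triad is *$\eta$-homogeneous* if $\min(\alpha,1-\alpha)\le\eta$. Following Gowers [7], it is *$(\eta,\psi)$-regular* if its graphs are $\psi(\delta)$-quasirandom and
$$\mathop{\mathbb E}_{x_0,x_1\in X,\ y_0,y_1\in Y,\ z_0,z_1\in Z}\ \prod_{a,b,c\in\{0,1\}}F(x_a,y_b,z_c)\le\eta\delta^4.\tag{1}$$
Measuring graph quasirandomness by 4-cycles instead changes $\psi$ only polynomially. The decomposition is *$(\eta,\psi)$-regular* if all but an $\eta$-fraction of the 3-sets are triangles of regular triads.

### Previous results

For general $k$-graphs, regularity lemmas require bounds of type $A_k$ (Moshkovitz and Shapira [12]). Under bounded dimension, the following was known.

- Chernikov and Towsner [3] proved that homogeneous decompositions exist for every $k$, without a bound. Terry and Wolf [17] treated $k=3$ using the general regularity lemma.
- For $k=3$, Terry [15] made $\ell$ polynomial in $1/\eta$, with $t$ still of type $A_3$.
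- For $k=3$ and polynomial $\psi$, Gishboliner, Shapira and Wigderson [6] proved the best previous bound, $t\le\operatorname{twr}(\operatorname{twr}(\operatorname{poly}(1/\eta)))$.
- Terry [16] showed that $t\ge\operatorname{twr}(\eta^{-\Omega(1)})$ can be necessary in dimension 1, once $\psi(x)$ is at most a suitable power of $x$. This formulation is from [6].

Conjecture 6.6 of [6] asserts that the double tower can be replaced by $\operatorname{twr}(\psi(\eta)^{-O(1)})$.

### New results

**Theorem A.** Let $d\ge1$ and let $\psi:(0,1]\to(0,1]$ be nondecreasing. Every 3-graph of dimension at most $d$ has an $(\eta,\psi)$-regular $(t,\ell)$-decomposition with
$$t\le\operatorname{twr}\Big(C\eta^{-4}\ln\tfrac1\eta+\log^*\tfrac1{\psi(\eta^C)}\Big),\qquad \ell\le(10^3/\eta)^{6d}.$$
Moreover, all but an $\eta$-fraction of the 3-sets lie in triads that are both regular and $\eta$-homogeneous.

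This proves the conjecture and matches Terry's lower bound up to the exponent in the height. That exponent depends on neither $d$ nor $\psi$.

The main step is the following packing theorem.

**Theorem B.** Let $k\ge3$ and $d\ge1$, and let $H:V_1\times\dots\times V_k\to\{0,1\}$ have dimension at most $d$. Then $H$ is $\varepsilon$-close to a function
$$\Phi\big((\kappa_i(x_{-i}))_{i},\ (\lambda_{ij}(x_{-\{i,j\}}))_{i<j}\big),\tag{2}$$
where each $\kappa_i$ takes at most $\ell\le(210k/\varepsilon)^d$ values and each $\lambda_{ij}$ takes at most $L\le2^{\varepsilon^{-C}}$ values.

Thus Haussler's bound $O(1/\varepsilon)^d$ holds in every arity, once information of lower arity is supplied.

Say that a map on $V_1\times\dots\times V_r$ has *complexity at most $b$* if it is a function of $a_1(x_{-1}),\dots,a_r(x_{-r})$, where each $a_i$ takes at most $2^b$ values. The function (2) has complexity at most $\log_2(\ell L^{k-1})$. The next theorem therefore shows that both the exponent $d$ and the exponential size of $L$ are necessary.

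**Theorem C.** Let $k\ge3$ and let $\varepsilon$ be small enough in terms of $k$.

1. For every $d\ge1$ and every $L$, some $H$ of dimension at most $d$ has no $\varepsilon$-approximation (2) with $\ell\le(256\varepsilon)^{-d}$.
2. Some $H$ of dimension at most 1 is $\varepsilon$-close only to functions of complexity $\Omega_k(\varepsilon^{-1/2})$.

A partition of all pairs of vertices of a 3-graph into graphs divides the 3-sets into cells, according to the graphs containing their three pairs. We call it an *$\varepsilon$-graph partition* if all but an $\varepsilon$-fraction of the 3-sets lie in $\varepsilon$-homogeneous cells.

**Corollary D.** Every 3-graph of dimension at most $d$ has an $\varepsilon$-graph partition into at most $2^{\varepsilon^{-C}}$ graphs. Some 3-graphs of dimension 1 require $2^{\Omega(\varepsilon^{-1/2})}$ graphs.

Section 6.2 of [6] gives a tower-type bound for graph partitions and conjectures a polynomial one. For partitions of the pairs as defined here, Corollary D rules out a polynomial bound.

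For general $k$ we use the cut norm of $F:V^j\to\mathbb R$,
$$\|F\|_\square=\max_{S_1,\dots,S_j\subseteq V^{j-1}}\Big|\mathbb E\,F(x)\prod_{i=1}^j1_{S_i}(x_{-i})\Big|.$$
An *$r$-system* $c$ consists of colourings $c_j$ of $V^j$ for $1\le j\le r$. For $x\in V^j$ with $j\le r+1$, put $\partial c(x)=(c_{|I|}(x_I))_{\emptyset\ne I\subsetneq[j]}$. The system is *$\theta$-regular* if, for every $2\le j\le r$ and every colour $a$, some $[0,1]$-valued function $p$ satisfies
$$\|1[c_j=a]-p\circ\partial c\|_\square\le\theta.$$

**Theorem E.** Let $k\ge3$ and $d,M\ge1$. Every $k$-graph of dimension at most $d$ is $\varepsilon$-close to a function of $\partial c$, where $c$ is a $2^{-N}$-regular $(k-1)$-system with at most $N$ colours per level, and
$$M\le N\le A_{k-1}\big(C\varepsilon^{-2}\ln\tfrac1\varepsilon+\log^*M\big).$$
The colouring $c_{k-1}$ uses at most $(420k/\varepsilon)^{kd}$ colours.

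For $k\ge4$ we know of no earlier bound below type $A_k$. We do not prove a matching Ackermann lower bound in that range. Our partitions are not required to be equitable.

### Method

Kupavskii and Zhivotovskiy [11] prove Haussler's lemma by observing that a deterministic learner sees only the labels on its sample. Objects with the same labels receive the same prediction, so accurate prediction bounds the size of a packing.

We instead predict one entry of a random $k$-dimensional grid from all the others. Each other entry ignores at least one coordinate of the hidden entry, so the predictor has bounded complexity. A second use of this argument gives the optimal exponent. Regularizing the result involves only colourings of arity at most $k-1$, which saves the Ackermann level.

Besides textbook facts, we use one result.

**Haussler's lemma** ([9]; see also [11]). A subset of $\{0,1\}^n$ of VC dimension at most $d$, with pairwise normalized Hamming distances at least $\delta$, has at most $e(d+1)(2e/\delta)^d$ elements.

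## 2. Prediction on a grid

Let $q\ge2$. A class $\mathcal C\subseteq[q]^X$ *shatters* $T\subseteq X$ if $\mathcal C|_T=[q]^T$. The following lemma is the one-inclusion algorithm of [10] in a list form (compare [8]). The learner names a value that the hidden label should not take.

**Lemma 1.** Suppose every set shattered by $\mathcal C$ has size at most $D$, an integer. Then there are maps $\rho_u:[q]^{X\setminus\{u\}}\to[q]$ such that every $w\in\mathcal C$ satisfies $\rho_u(w_{-u})=w_u$ for at most $D$ positions $u$.

*Proof.* A *line* in direction $u$ is a set of $q$ words that agree off $u$. Let $e(\mathcal C)$ count the lines contained in $\mathcal C$. We show $e(\mathcal C)\le D|\mathcal C|$ by induction on $|X|$. If $X=\emptyset$ or $D=0$, there are no lines.

Otherwise fix $u$, and let $\mathcal C_j\subseteq[q]^{X\setminus\{u\}}$ consist of the words with at least $j$ extensions in $\mathcal C$. Then $\sum_{j=1}^q|\mathcal C_j|=|\mathcal C|$. Sets shattered by $\mathcal C_j$ have size at most $D$, and those shattered by $\mathcal C_q$ have size at most $D-1$.

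There are $|\mathcal C_q|$ lines in direction $u$. A line on $X\setminus\{u\}$ that occurs in $j$ of the $q$ slices of $\mathcal C$ lies in each of $\mathcal C_1,\dots,\mathcal C_j$. Hence
$$e(\mathcal C)\le|\mathcal C_q|+\sum_{j=1}^qe(\mathcal C_j)\le D|\mathcal C|.$$

The same bound holds for every subclass. By Hall's theorem, each line in $\mathcal C$ can be assigned to one of its words so that no word receives more than $D$ lines.

If all extensions of $w_{-u}$ lie in $\mathcal C$, let $\rho_u$ output the $u$-th letter of the word that received this line. Otherwise let it output a letter whose extension is not in $\mathcal C$. ∎

The next lemma is Erdős's box theorem [5].

**Lemma 2.** Let $r\ge2$ and $m=\lceil(t+rs^2)\delta^{-s^{r-1}}\rceil$. Every $T\subseteq[m]^r$ with $|T|\ge\delta m^r$ contains a box with side lengths $s,\dots,s,t$.

*Proof.* Choose $s$ independent points in each of the first $r-1$ coordinates. Let $Y$ count the $v\in[m]$ that extend all $s^{r-1}$ resulting tuples to elements of $T$. Jensen's inequality, applied once per coordinate, gives $\mathbb EY\ge\delta^{s^{r-1}}m\ge t+rs^2$. Outcomes with a repeated point have probability at most $rs^2/m$, so they contribute at most $rs^2$. Some outcome without repetition therefore has $Y\ge t$. ∎

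A map $f:V_1\times\dots\times V_r\to[q]$ *contains* a pattern $P:[s]^{r-1}\times[t]\to[q]$ if there are maps $\phi_i$ with $f(\phi_1(u_1),\dots,\phi_r(u_r))=P(u)$ for all $u$. Otherwise $f$ *omits* $P$.

**Lemma 3.** Suppose $f$ omits $P$, and let $m$ be as in Lemma 2. Then some $g:V_1\times\dots\times V_r\to[q]$ of complexity at most $m^r\log_2q$ satisfies $\Pr[g=f]\le\delta$.

*Proof.* Let $\mathcal C$ be the class of all arrays $[m]^r\to[q]$ that omit $P$. A shattered set cannot contain a box with sides $s,\dots,s,t$, so it has size less than $\delta m^r$. Take the maps $\rho_u$ from Lemma 1.

Sample independent points $v_{i,1},\dots,v_{i,m}\in V_i$ for each $i$. The array $W(u)=f(v_{1,u_1},\dots,v_{r,u_r})$ lies in $\mathcal C$. By averaging, some fixed position $u$ satisfies
$$\Pr[\rho_u(W_{-u})=W(u)]\le\delta.$$
Write $x_i=v_{i,u_i}$. Fix all other sample points so that this inequality still holds over the choice of $x$, and put $g(x)=\rho_u(W_{-u})$.

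We have $W(u)=f(x)$. Each $u'\ne u$ has $u'_i\ne u_i$ for some $i$, and then $W(u')$ depends only on $x_{-i}$. Grouping the entries by the first such $i$ gives the complexity bound. ∎

## 3. Proof of Theorem B

Put $s=d+1$ and $\delta=\varepsilon/(7k)$. Index $[t]$ by the subsets $S$ of $[s]^{k-1}$, and let $P^\circ(u,S)=1[u\in S]$. In any copy of $P^\circ$ the maps $\phi_i$ are injective, so a copy gives a shattered box. Thus $H$ omits $P^\circ$ under every ordering of its coordinates.

Apply Lemma 3 with $q=2$ and negate the output. We obtain
$$\Pr\big[H(x)\ne\Phi_0(a_1(x_{-1}),\dots,a_k(x_{-k}))\big]\le\delta,\tag{3}$$
where the $a_i$ take values in a set $\mathcal A$ with $\log_2|\mathcal A|\le\varepsilon^{-C}$.

We will compress the $a_i$ one at a time. Fix $i$, and write $x=(y,z)$ with $z\in V_i$ and $y\in Y=\prod_{j\ne i}V_j$. Let $\operatorname{dist}$ denote normalized Hamming distance.

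**Lemma 4.** Let $z_1,\dots,z_n\in V_i$ with $n\ge s$, and put $w(y)=(H(y,z_p))_{p\le n}$. There are

- a map $g$ on $Y$ of complexity at most $(n/\delta)^C$,
- a map $\kappa$ on $Y$ with at most $e(d+1)(2e/\delta)^d$ values, and
- words $\hat w(y)\in\{0,1\}^n$ determined by $(g(y),\kappa(y))$,

such that $\mathbb E_y\operatorname{dist}(w(y),\hat w(y))\le2\delta$.

*Proof.* For an $s$-set $J\subseteq[n]$, consider the map $y\mapsto w(y)|_J\in\{0,1\}^s$. It omits the pattern
$$(u,S)\mapsto\big(1[(u,j)\in S]\big)_{j\in[s]},\qquad u\in[s]^{k-2},\ S\subseteq[s]^{k-1},$$
since a copy would give a copy of $P^\circ$ in $H$, with the coordinates reordered.

Apply Lemma 3 with $r=k-1$, $q=2^s$ and error $\delta/n^s$. It gives $g_J$ of complexity at most $(n/\delta)^C$ with $\Pr[g_J(y)=w(y)|_J]\le\delta/n^s$. Put $g=(g_J)_J$. Complexities add under forming tuples, so $g$ has the required complexity.

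For each value $\gamma=(\gamma_J)_J$ of $g$, let
$$\mathcal F_\gamma=\{v\in\{0,1\}^n: v|_J\ne\gamma_J\text{ for every }J\}.$$
This class shatters no $s$-set, so its VC dimension is at most $d$. By the union bound, $w(y)\in\mathcal F_{g(y)}$ with probability at least $1-\delta$.

Fix and enumerate a maximal $\delta$-separated subset of each $\mathcal F_\gamma$. Haussler's lemma bounds its size. Let $\hat w(y)$ be the element nearest to $w(y)$ in the subset for $\gamma=g(y)$, and let $\kappa(y)$ be its index. If $\mathcal F_\gamma$ is empty, use the zero word. By maximality, the distance is at most $\delta$ whenever $w(y)\in\mathcal F_{g(y)}$. ∎

For $\alpha\in\mathcal A$, let $h_\alpha(y,z)$ be the current approximation $\Phi_0(a_1,\dots,a_k)$ with $a_i(y)$ replaced by $\alpha$. Draw independent $z_1,\dots,z_n\in V_i$, where $n=s+\lceil\delta^{-2}\ln(2|\mathcal A|)\rceil$. Put
$$R_y(\alpha)=\Pr_z[h_\alpha(y,z)\ne H(y,z)],\qquad w_\alpha(y)=(h_\alpha(y,z_p))_{p\le n},$$
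$$\Delta(y)=\max_\alpha\big|R_y(\alpha)-\operatorname{dist}(w_\alpha(y),w(y))\big|.$$
For each $y$, Hoeffding's maximal inequality gives $\mathbb E\Delta(y)\le\sqrt{\ln(2|\mathcal A|)/(2n)}\le\delta$. Fix a sample with $\mathbb E_y\Delta(y)\le\delta$, and apply Lemma 4 to it.

Let $a_i'(y)$ be the first $\alpha$ that minimizes $\operatorname{dist}(w_\alpha(y),\hat w(y))$. By minimality and the triangle inequality,
$$R_y(a_i'(y))\le R_y(a_i(y))+2\Delta(y)+2\operatorname{dist}(w(y),\hat w(y)).$$
So replacing $a_i$ by $a_i'$ increases the error by at most $6\delta$. The new map still takes values in $\mathcal A$.

The value $a_i'(y)$ is determined by $\kappa(y)$, $g(y)$, and the values $a_j((y,z_p)_{-j})$ for $j\ne i$ and $p\le n$. Each of these last values ignores coordinate $j$ of $y$. Hence $a_i'$ is a function of $\kappa_i:=\kappa$ and of a map on $Y$ of complexity at most
$$(n/\delta)^C+n\log_2|\mathcal A|\le\varepsilon^{-C'}.$$

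Make this replacement for $i=1,\dots,k$ in turn. Later steps do not change the maps already constructed. The final error is at most $(6k+1)\delta\le\varepsilon$.

Each pair $i<j$ now carries two colourings of the tuples $x_{-\{i,j\}}$, one from step $i$ and one from step $j$. Let $\lambda_{ij}$ record both. Finally, $e(d+1)(14ek/\varepsilon)^d\le(210k/\varepsilon)^d$. ∎

## 4. Proof of Theorem E

An approximation to $H$ survives small changes to its colourings. We may therefore regularize the colourings by editing them, as in the regular approximation lemma of Rödl and Schacht [13]. We prove the version we need with explicit bounds. The editing step follows Conlon and Fox [4], and the use of entropy follows Tao [14].

We use that $A_{j+1}(x)\ge A_j(x)\ge2^x$ and
$$A_j^{(y)}(A_{j+1}(x))=A_{j+1}(x+y).\tag{4}$$

**Proposition 5.** For each $r\ge2$ there are constants $\gamma_r,D_r$ with the following property. Let $2\le\ell\le M$ be integers with $M\ge1/\varepsilon$, and put
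$$h=\lceil2\varepsilon^{-2}\ln\ell\rceil,\qquad B=A_{r-1}^{(D_rh)}(M).$$
Let $|V|\ge B$, $f:V^r\to[\ell]$ and $P_0:V^{r-1}\to[M]$. Then there are an integer $N\in[M,B]$, a $2^{-N}$-regular $r$-system $c$ with at most $N$ colours per level, and a map $\pi$, such that $c_r$ takes values in $[\ell]$ and
$$\Pr[c_r\ne f]\le\gamma_r\varepsilon,\qquad\Pr[\pi\circ c_{r-1}\ne P_0]\le\gamma_r\varepsilon.$$

*Proof.* Put $\gamma_1=0$ and $\gamma_r=1+2r\gamma_{r-1}$. We use induction on $r$.

Let $U(m)=m$ if $r=2$, and $U(m)=A_{r-1}(2D_{r-1}m^3+m)$ if $r\ge3$. We have the following statement.

> $(*)$ Let $m\ge1/\varepsilon$, $|V|\ge U(m)$ and $P:V^{r-1}\to[m]$. For some $N\in[m,U(m)]$ there is a $2^{-N}$-regular $(r-1)$-system with at most $N$ colours per level, whose top colouring takes values in $[m]$ and is $\gamma_{r-1}\varepsilon$-close to $P$.

For $r=2$, take $c_1=P$. For $r\ge3$, use (4) and the induction hypothesis with $\ell=M=m$, where $h\le2m^3$.

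Put $\theta(m)=2^{-U(m)-1}$. Choose $D_r$, depending only on $r$, so that $R=A_{r-1}^{(D_r)}$ satisfies
$$R(m)\ge m\,2^{2rm/\theta(m)^2}\qquad(m\ge2).$$
This is possible because polynomials and exponentials are bounded by fixed iterates of $A_{r-1}$. In particular, $R(m)$ is at least $U(m)$ and at least $(r+m)/\theta(m)^2$.

**Step 1: two nested colourings.** For a colouring $Q$ of $V^{r-1}$, put $Q^*(x)=(Q(x_{-i}))_{i\le r}$. Let $p^Q(x)$ be the conditional distribution of $f(x)$ given $Q^*(x)$. Let $\operatorname{Ent}(Q)\in[0,\ln\ell]$ be the corresponding conditional entropy. If $Q'$ refines $Q$, then Pinsker's and Jensen's inequalities give
$$\mathbb E\|p^{Q'}-p^Q\|_1\le\sqrt{2(\operatorname{Ent}(Q)-\operatorname{Ent}(Q'))}.\tag{5}$$

Call $Q$ *$\theta$-stable* if refining it by any $r$ subsets of $V^{r-1}$ lowers the entropy by at most $\theta^2/2$. Any colouring becomes $\theta$-stable after at most $2\theta^{-2}\ln\ell$ such refinements. Each multiplies the number of colours by at most $2^r$.

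Put $M_i=R^{(i)}(M)$. Starting from $P_0$, choose $P_{i+1}$ to be a $\theta(M_i)$-stable refinement of $P_i$ with at most $M_{i+1}$ colours. For some $i<h$, the entropy drops by at most $\varepsilon^2/2$ from $P_i$ to $P_{i+1}$. Write $P=P_i$, $Q=P_{i+1}$, $m=M_i$ and $\theta=\theta(m)$. Then $R(m)\le B$, and (5) gives $\mathbb E\|p^Q-p^P\|_1\le\varepsilon$.

**Step 2: editing $f$.** Choose a stochastic matrix $K_x$, depending only on $Q^*(x)$, that realizes a maximal coupling of $p^Q(x)$ with $p^P(x)$. Let $g(x)$ be the distribution $K_x(f(x),\cdot)$. A colour drawn from $g(x)$ differs from $f(x)$ with overall probability $\frac12\mathbb E\|p^Q-p^P\|_1\le\varepsilon/2$.

For each colour $a$,
$$g_a(x)-p_a^P(x)=\sum_bK_x(b,a)\big(1[f(x)=b]-p_b^Q(x)\big).$$
Test this against sets $S_1,\dots,S_r$, and let $Q'$ be the refinement of $Q$ by these sets. Conditioning on $Q'^*(x)$ bounds the absolute value of the result by $\mathbb E\|p^{Q'}-p^Q\|_1$. By stability and (5),
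$$\|g_a-p_a^P\|_\square\le\theta.$$

**Step 3: the lower levels.** Apply $(*)$ to $P$ to obtain $N$ and $c_1,\dots,c_{r-1}$. Since $P$ refines $P_0$, this also supplies $\pi$.

Write $p^P=p\circ P^*$, letting $p$ be an arbitrary distribution on colour tuples that do not occur. Let $\Omega=\{x:c_{r-1}^*(x)=P^*(x)\}$. Define $g'=g$ on $\Omega$ and $g'=p\circ c_{r-1}^*$ elsewhere. Then
$$g'_a-p_a\circ c_{r-1}^*=1_\Omega\,(g_a-p_a^P).$$
The indicator $1_\Omega$ has the form $\prod_i1_{S_i}(x_{-i})$, so this function has cut norm at most $\theta$. Also $\Pr[x\notin\Omega]\le r\gamma_{r-1}\varepsilon$.

**Step 4: rounding.** Draw the colours $c_r(x)$ independently from $g'(x)$. Put $n=|V|$, so that $\theta^2n\ge r+\ell$. By Hoeffding's inequality, the probability that $\|1[c_r=a]-g'_a\|_\square>\theta$ for some $a$ is at most
$$2\ell\cdot2^{rn^{r-1}}e^{-2\theta^2n^r}<\tfrac12.$$
By Markov's inequality, $c_r$ is $\gamma_r\varepsilon$-close to $f$ with probability at least $1/2$. Choose an outcome with both properties. The regularity error at level $r$ is at most $2\theta=2^{-U(m)}\le2^{-N}$. ∎

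*Proof of Theorem E.* Apply Theorem B with error $\varepsilon/2$ and all $V_i=V$. The colouring $f=(\kappa_i)_i$ of $V^{k-1}$ has at most $(420k/\varepsilon)^{kd}$ colours. The colouring $P_0=(\lambda_{ij})_{i<j}$ of $V^{k-2}$ has at most $2^{\varepsilon^{-C}}$ colours.

We use Proposition 5 with $r=k-1$, error $\varepsilon'=\varepsilon/(2k^2\gamma_r)$, and initial size $M'=\lceil\max(M,2^{\varepsilon^{-C}})\rceil$ for a large enough $C$. Here $h\le C\varepsilon^{-2}\ln(1/\varepsilon)$. Since $M'\le A_{k-1}(\log^*M')$, equation (4) gives
$$B\le A_{k-1}(D_rh+\log^*M'),$$
which is within the claimed bound.

If $|V|<B$, take $c_1$ injective, all other colourings constant, and $N=B$. Otherwise take the system from Proposition 5. In (2), read each $\kappa_i$ from $c_{k-1}$ and each $\lambda_{ij}$ from $\pi\circ c_{k-2}$. This adds error at most $\big(k+\binom k2\big)\gamma_r\varepsilon'\le\varepsilon/2$. ∎

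## 5. Proof of Theorem A

Put
$$\beta=\eta/20,\qquad q=\lceil1/\beta\rceil,\qquad \ell=(1260/\beta^2)^{3d}\le(10^3/\eta)^{6d},\qquad\delta_0=(\beta/\ell)^3.$$
Let $n=|V|$. If $n<q$, the partition into singletons works, so assume $n\ge q\ge40$.

Apply Theorem E with $k=3$, $\varepsilon=\beta^2$ and
$$M=\big\lceil\max\{1/\psi(\delta_0),\ (\beta\delta_0^4)^{-2}\}\big\rceil.$$
Put $\theta=1/M$. Refine the partition $c_1$ by a partition into $q$ nearly equal sets. There are now $t\le qN\le N^2\le2^N$ classes, each of size at most $2\beta n$. Since $\delta_0\ge\eta^C$, the number $t$ satisfies the stated bound.

Call a class *small* if it has fewer than $n/N^3$ vertices. Small classes cover at most $\beta n$ vertices.

For each ordered pair $(X,Y)$ of distinct classes, $c_2$ partitions $X\times Y$ into at most $\ell$ graphs. If neither class is small, each graph is within $N^62^{-N}$ of a constant in the cut norm normalized to $X\times Y$. It is therefore $\theta$-quasirandom, because $2N^62^{-N}\le1/N\le\theta$.

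**Choosing the decomposition.** An ordered triple $(x,y,z)$ from distinct classes determines a triad through $c_2(x,y)$, $c_2(x,z)$ and $c_2(y,z)$. Call a triple of $V^3$ *bad* in any of the following cases.

- Two of its vertices share a class. This has probability at most $6\beta$.
- One of its vertices lies in a small class. This has probability at most $3\beta$.
- One of its three graphs has density below $\beta/\ell$. This has probability at most $3\beta$.
- Its triad is not $\beta$-homogeneous. The approximation from Theorem E is constant on each triad, so this has probability at most $\varepsilon/\beta=\beta$.

Order the classes at random. Between classes $X<Y$, use the partition of $X\times Y$ given by $c_2$. For a 3-set meeting three classes, its increasing ordering is uniform among its six orderings. So the expected number of 3-sets that meet fewer than three classes or have a bad increasing ordering is at most
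$$13\beta n^3/6\le\eta\binom n3.$$
Fix an order achieving this.

**Regularity of the remaining triads.** Each remaining 3-set lies in a $\beta$-homogeneous triad with $\delta\ge\delta_0$ and $\theta$-quasirandom graphs. Since $\theta\le\psi(\delta_0)\le\psi(\delta)$, it remains to check (1).

Let $W(x_0,y_0,z_0)$ be the probability, over $x_1,y_1,z_1$, that the nine edges of the octahedron outside the triangle $x_0y_0z_0$ all belong to the triad. The graph counting lemma, which loses at most $\theta$ per edge, gives
$$|\mathbb E1_T-\delta|\le3\theta,\qquad|\mathbb E1_TW-\delta^4|\le12\theta,\qquad|\mathbb E1_TW^2-\delta^7|\le21\theta.$$
Hence $\mathbb E1_T(W-\delta^3)^2\le48\theta$.

We also have $|F|\le1_T$ and $\mathbb E|F|=2\alpha(1-\alpha)\mathbb E1_T\le2\beta(\delta+3\theta)$. Using $\theta\le(\beta\delta^4)^2$, the left side of (1) is at most
$$\mathbb E|F|W\le2\beta\delta^3(\delta+3\theta)+\sqrt{48\theta}\le10\beta\delta^4\le\eta\delta^4.\qquad∎$$

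## 6. Lower bounds and graph partitions

### Proof of Theorem C(1)

Put $q=\lfloor1/(8\varepsilon)\rfloor\ge1/(16\varepsilon)$. Let $V_1=\dots=V_{k-1}=[n]$ and $V_k=[d]\times[q]$. For $\gamma\in[q]^d$, put $S_\gamma=\{(j,u):u\le\gamma_j\}$. Choose $\chi:[n]^{k-1}\to[q]^d$ uniformly at random, and let
$$H(y,z)=1[z\in S_{\chi(y)}].$$

*Dimension.* Any $d+1$ elements of $V_k$ include two with the same first coordinate, and the slices at these two elements are nested. So no box having these elements as a side is shattered.

The slices indexed by $V_k$ form $d$ chains. They therefore cut out at most $d$ singletons from any box, and cannot shatter a box with more than $d$ points. Thus $H$ has dimension at most $d$.

*Approximation.* Suppose $\ell\le(256\varepsilon)^{-d}\le(q/16)^d$. Fix all the data in (2) except $\kappa_k$. As $n\to\infty$, there are $\exp(O(n^{k-2}))$ choices. For each $y$, the possible values of $\kappa_k(y)$ give at most $\ell$ candidate subsets of $V_k$.

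If $S_\gamma$ and $S_{\gamma'}$ are both $4\varepsilon$-close to one candidate, then $\|\gamma-\gamma'\|_1\le8\varepsilon dq\le d$. There are at most $2^d\binom{2d}d\le8^d$ integer vectors of norm at most $d$. So $S_{\chi(y)}$ is $4\varepsilon$-close to some candidate with probability at most $\ell(8/q)^d\le1/2$, independently over $y$.

An $\varepsilon$-approximation requires this event for at least three quarters of the $y$. By Hoeffding's inequality, that has probability at most $\exp(-n^{k-1}/8)$. A union bound finishes the proof for large $n$. ∎

### Proof of Theorem C(2)

We use a sparse version of the addressing argument from simultaneous communication complexity [1].

Put $r=k-1$, $m=\lfloor(16\varepsilon)^{-3/2}\rfloor$ and $p=m^{-2/3}$. In a $p$-random subset of $[m]^r$, the expected number of boxes with all sides of size 2 is at most
$$(m^2/2)^rp^{2^r}\le pm^r/4,$$
because $r\le\frac23(2^r-1)$. Deleting one point from each box shows that there is a set $T\subseteq[m]^r$ with no such box and $|T|\ge pm^r/2$.

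Let $V_1=\dots=V_r=[m]$ and $V_k=2^T$, and put $H(y,S)=1[y\in S]$.

*Dimension.* Consider a box with all sides of size 2. If it is shattered by the slices indexed by $V_k$, then it lies in $T$, which is impossible.

A box shattered in another direction has the form $B\times\{S,S'\}$. The traces $B\times\{S,S'\}$ and $B\times\{S\}$ come from two distinct points $v,v'\in[m]$. Then $\{v,v'\}\times B\subseteq S\subseteq T$, which is again impossible. So the dimension is at most 1. Note that this argument used only nonempty traces.

*Approximation.* Suppose $H$ is $\varepsilon$-close to $\Phi(a_1,\dots,a_k)$, of complexity $b$. The slice of this approximation at $S$ is determined by the functions $a_i(\cdot,S)$ on $[m]^{r-1}$, for $i\le r$. So there are at most $2^{brm^{r-1}}$ different slices.

For at least half of the sets $S$, the slice differs from $S$ in at most $2\varepsilon m^r\le|T|/4$ points. By Hoeffding's inequality, any fixed set is this close to at most an $e^{-|T|/8}$ fraction of the subsets of $T$. Hence $brm^{r-1}\ge|T|/8-1$, and
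$$b\ge\frac{m^{1/3}/16-1}{r}=\Omega_k(\varepsilon^{-1/2}).\qquad∎$$

### Proof of Corollary D

*Lower bound.* Take the last construction with $k=3$ and error $9\varepsilon$. Duplicate vertices, uniformly within each class, until the three classes have equal size. View the result as a tripartite 3-graph.

The two sides of a shattered $K_{2,2}$ would lie in two different classes, and all nonempty traces would come from the third class. Neither side could contain two copies of one vertex. The argument above therefore shows that the dimension is at most 1.

Suppose this 3-graph has an $\varepsilon$-graph partition into $K$ graphs. The majority value on each cell errs on at most a $2\varepsilon$-fraction of all 3-sets, hence on at most a $9\varepsilon$-fraction of the transversal triples. Keeping one random copy of each original vertex preserves this error in expectation. We obtain a $9\varepsilon$-approximation of complexity $\log_2K$, so $\log_2K=\Omega(\varepsilon^{-1/2})$.

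*Upper bound.* Let $\xi$ be a small constant multiple of $\varepsilon^2$, and put $q=\lceil1/\xi\rceil$. If $|V|<q$, use one graph per pair. Otherwise take the approximation (3) with error $\xi$. Split $V$ into $q$ nearly equal blocks and order them at random.

Colour a pair $x,y$, with $x$ in an earlier block than $y$, by its two blocks and by $(a_i(x,y))_{i\le3}$. Give all pairs inside blocks one extra colour. This uses at most $2^{\varepsilon^{-C}}$ colours.

For a 3-set meeting three blocks, its colours determine the approximation at its increasing ordering. So, for some order of the blocks, a function of the cell errs on an $O(\xi)$-fraction of the 3-sets. This fraction is at most $\varepsilon^2$ by the choice of $\xi$. The cells that are not $\varepsilon$-homogeneous then cover at most an $\varepsilon$-fraction of the 3-sets. ∎

## 7. A polynomial bound in the Chernikov–Towsner packing lemma

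A *fibre* of $S\subseteq V_1\times\dots\times V_r$ is obtained by fixing at least one argument of $1_S$, and is viewed as a function on the whole product. Chernikov and Towsner [2, 3] proved the following statement with no explicit bound in place of $K$. The same method makes it polynomial.

**Proposition 6.** Suppose a family $\mathcal F$ of subsets of $V_1\times\dots\times V_r$ shatters no box with sides of size $d+1$. Then there are $K\le\varepsilon^{-O_{r,d}(1)}$ and a subfamily $\mathcal G$ of size at most $K$ with the following property. Every $S\in\mathcal F$ is $\varepsilon$-close to a Boolean combination of the members of $\mathcal G$ and at most $K$ fibres of members of $\mathcal G\cup\{S\}$.

*Proof.* Put $k=r+1$ and $\delta=\varepsilon^2/8$. Let $m$ and $\mathcal C$ be as in the proof of Lemma 3, for the $k$-dimensional pattern $P^\circ$. Put $K=m^k$. The Sauer–Shelah lemma gives $\log_2|\mathcal C|\le\delta K\log_2(e/\delta)\le\varepsilon K$.

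If the conclusion fails, we can successively choose $S_1,\dots,S_m\in\mathcal F$ so that $S_j$ has no such approximation with $\mathcal G=\{S_1,\dots,S_{j-1}\}$. Sample a random grid as in Lemma 3. The array
$$W(u,j)=1[(v_{1,u_1},\dots,v_{r,u_r})\in S_j]$$
lies in $\mathcal C$.

Reveal its entries in a fixed order with $j$ nondecreasing. Predict each entry by majority vote among the members of $\mathcal C$ consistent with the earlier entries. Each mistake at least halves this set, so there are at most $\varepsilon K$ mistakes. Some position $(u,j)$ is therefore mispredicted with probability at most $\varepsilon$.

Fix the sample points other than $x_i=v_{i,u_i}$ so that this bound persists. As a function of $x$, each earlier entry is either one of $S_1,\dots,S_{j-1}$ or a fibre of one of $S_1,\dots,S_j$. This contradicts the choice of $S_j$. ∎
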